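\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\pr}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\bfd}{\mathbf d}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\Gen}{\texttt{SEQ-GEN}}
\newcommand{\Nb}{\texttt{Neighbour}}
\newcommand{\Run}{\texttt{Run}}
\newcommand{\Sign}{\texttt{Sign}}

\title{Linear-time uniform generation of graphs with given degrees\\ up to the square-root threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a simple graph with a given degree sequence can be generated, with exactly the uniform distribution, in expected time $O(M)$ whenever $\Delta^2\le(1-\eps)M$. Here $M$ is the degree sum, $\Delta$ is the largest degree and $\eps>0$ is fixed. Linear time was previously known for $\Delta^4=O(M)$. Replacing $1-\eps$ by $1+\eps$ would yield a quadratic-time sampler for every degree sequence. The method also gives expected time (i) $O(nd)$ for $d$-regular graphs for every $d$, where $O(nd+d^4)$ was known for $d=o(\sqrt n)$, and (ii) $O(n)$ for power-law degree sequences with any exponent greater than $2$, where the exponent previously had to exceed $2.881$. The algorithm draws each edge from its exact conditional distribution, using a subcritical recursion in place of a computation of that distribution.
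\end{abstract}

\noindent\textbf{Keywords:} exact sampling, random graphs, switchings, Bernoulli factories

\section{Introduction}

We study how quickly one can generate a uniformly random simple graph on $n$ vertices with a prescribed degree sequence $\bfd$, of sum $M$ and maximum $\Delta$. Rejection sampling from the configuration model is efficient only for very small degrees. McKay and Wormald~\cite{MW} removed loops and multiple edges by switchings, and obtained a polynomial-time exact sampler for $\Delta^4=O(M)$. Gao and Wormald extended this approach to $d$-regular graphs with $d=o(\sqrt n)$~\cite{GW17}, and to power-law sequences with exponent greater than about $2.881$~\cite{GW18}. Arman, Gao and Wormald~\cite{AGW} then introduced incremental relaxation, which reduced the expected times in these three settings to $O(M)$, $O(nd+d^4)$ and $O(n)$. (For the last of these see also~\cite{Allendorf}.) As far as we know, these are still the best bounds for exact sampling in linear time or close to it.

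Markov chains reach more sequences, at a much higher cost. Jerrum and Sinclair~\cite{JS90} treated a class containing all regular sequences, and G\"obel, Liu, Manurangsi and Pappik~\cite{GLMP} showed how to turn rapid mixing into exact sampling. Recently Fu, Qin and Wang~\cite{FQW} proved rapid mixing for all bipartite sequences. A preprint of OpenAI~\cite{OAI}, which we do not use, announces a mixing time of at most $2n^8$ for the switch chain, and a polynomial-time exact sampler, for all graphical sequences. The fast approximate samplers that we know of need small degrees. For example, Robertson~\cite{Rob} bounds the mixing time by $O(\Delta^2M\log M)$ when $\Delta^8$ is at most a small multiple of $M$, and the sequential algorithms of~\cite{BKS,KVV} are shown to be asymptotically uniform for $\Delta$ up to about $M^{1/4}$.

Our aim is linear time for $\Delta$ as large as $(1-\eps)\sqrt M$, a range that includes dense graphs. The algorithm of~\cite{AGW} performs up to about $\Delta^2$ switchings, each of which can force a restart with probability of order $\Delta^2/M$. This is the source of the condition $\Delta^4=O(M)$. We avoid such an accumulation of small losses by drawing every edge from its exact conditional distribution.

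The idea is as follows. Given the edges already exposed, the probability of a further edge $e$ is $p+p(1-p)y$, where $p$ is explicit and $y$ is small but unknown. To sample $e$ exactly, it suffices to have a small random variable with mean $y$. We express $y$ as the expectation of a random polynomial in the analogous errors of slightly more conditioned problems. If the linear coefficients of this polynomial have expected total size less than $1$, then it can be evaluated recursively, and the recursion dies out after $O(1)$ expected calls. A switching identity gives total size exactly $1$, after some cancellation. The degree constraints then supply the saving. To obtain the cancellation, we must compare errors under different conditionings, and we do this by averaging over many random neighbours of a vertex.

Several ingredients come from earlier work. Recursive sampling of exact marginals is due to Anand and Jerrum~\cite{AJ}, and was combined with Bernoulli factories for the hard sphere model in~\cite{AGPP}. Liebenau and Wormald~\cite{LW} used contracting recursions for edge probabilities in asymptotic enumeration. The approximation $p$ comes from the $\beta$-model~\cite{CDS,BH}. Its accuracy is known for dense sequences~\cite{IM} and for sparse ones~\cite{GO}, and we prove a version that covers both and allows forbidden pairs. At the bottom of the recursion we use a slow sampler based on~\cite{JS89,JS90}, made exact as in~\cite{GLMP}.

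Section~\ref{s:results} states the results, and Section~\ref{s:exp} describes the recursion in a general setting. The algorithm is defined and analysed in Section~\ref{s:alg}. Regular and power-law sequences are treated in Sections~\ref{s:reg} and~\ref{s:pl}.

\section{Main results}\label{s:results}

Throughout, the input $\bfd=(d_1,\dots,d_n)$ is graphical and has positive terms, so $n\le M$. An array access, an arithmetic operation and a random choice with given rational probabilities each count as one step.

\begin{thm}\label{t:main}
Fix $\eps>0$. If $\Delta^2\le(1-\eps)M$, then algorithm \Gen\ outputs an exactly uniform graph with degree sequence $\bfd$ in expected time $O(M)$.
\end{thm}

We prove a more general statement. Call $\bfd$ \emph{$\eps$-tame} if there is a symmetric matrix $(q_{uw})$ with row sums $d_u$ such that, for all $u$ and $w$ (including $u=w$),
\[
\eps\,\frac{d_ud_w}{M}\le q_{uw}\le\min\Big\{1-\eps,\ \frac{d_ud_w}{\eps M}\Big\}.
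\]
The algorithm is not given this matrix. The diagonal entries show that $\Delta^2\le M/\eps$.

\begin{thm}\label{t:tame}
The conclusion of Theorem~\ref{t:main} holds for all $\eps$-tame sequences.
\end{thm}

Theorem~\ref{t:main} is the case $q_{uw}=d_ud_w/M$. The dense sequences called tame in~\cite{BH} are also covered, as is seen by mixing their maximum entropy matrix with a small multiple of $(d_ud_w/M)$. For regular graphs no restriction remains.

\begin{thm}\label{t:reg}
For all $1\le d<n$ with $nd$ even, a uniformly random $d$-regular graph on $n$ vertices can be generated in expected time $O(nd)$, with an absolute implicit constant.
\end{thm}

The next result allows degrees far above $\sqrt M$. Let $J$ be the sum of the $\Delta$ largest degrees, as in~\cite{GO}. Following~\cite{GW18}, $\bfd$ is \emph{power-law distribution-bounded} with exponent $\tau$ if, for a constant $K$ and all $i\ge1$, at most $Kni^{1-\tau}$ degrees are at least $i$.

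\begin{thm}\label{t:pl}
There is an absolute constant $c_0>0$ such that, if $J\le c_0M$, a uniformly random graph with degree sequence $\bfd$ can be generated in expected time $O(M)$. In particular, expected time $O(n)$ suffices for power-law distribution-bounded sequences with any fixed exponent $\tau>2$.
\end{thm}

These times are optimal up to constant factors, since the output has $M/2$ edges. Our constants are very large, and we make no claim of practicality. We do not obtain linear time for \emph{every} graphical sequence. The following observation shows that to pass the constant $1$ in Theorem~\ref{t:main}, one has to deal with all sequences.

\begin{prop}
Suppose that for some $\eps>0$ there is an exact sampler with expected time $O(M)$ for all graphical sequences with $\Delta^2\le(1+\eps)M$. Then every graphical sequence can be sampled exactly in expected time $O(n^2)$.
\end{prop}

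\begin{proof}
Add $k=\lceil n/\eps\rceil$ vertices that are adjacent to all other vertices. This gives a bijection between the realisations of the old and new sequences. The new sequence has $\Delta'=n+k-1\le(1+\eps)k$ and $k\Delta'\le M'=O(n^2)$, so $\Delta'^2\le(1+\eps)M'$.
\end{proof}

\section{Exact sampling from contracting expansions}\label{s:exp}

A \emph{$p$-coin} is a Bernoulli variable with mean $p$, and a \emph{sign} is a random variable with values in $\{-1,0,1\}$. We use the following Bernoulli factory.

\begin{lemma}[Huber \cite{Huber}]\label{l:huber}
Let $\lambda>1$ and $0<\eta<1$ be given. From independent $p$-coins, where $p\le(1-\eta)/\lambda$ is unknown, one can produce a $\lambda p$-coin using at most $9.5\lambda/\eta$ coins in expectation.
\end{lemma}

In our applications, the other work done by this factory is of the same order as the bound on the number of coins.

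\begin{cor}\label{c:amp}
Let $B$ and $\eta\le B/2$ be given, and suppose that $|Z|\le B$ and $|\E Z|\le\eta/2$. A sign with mean $\E Z/\eta$ can be produced from $O(B^2/\eta^2)$ independent copies of $Z$ in expectation.
\end{cor}

\begin{proof}
Rescale so that $B=1$. One copy of $Z$ gives a $(1-\E Z)/2$-coin. Multiply its probability by $2/(1+\eta)$, which gives at most $1-\eta/4$. Take the complement, and multiply by $(1+\eta)/(2\eta)$. The result is a coin with probability $(1+\E Z/\eta)/2\le3/4$.
\end{proof}

Let $(y_i)$ be a family of unknown real numbers. An \emph{expansion} of a number $Y$ is a randomised procedure that outputs a formal polynomial $\Phi$ in the $y_i$, with rational coefficients, such that $\E\Phi=Y$ when the true values are substituted. It has \emph{size} at most $B$ if the degree, the number of terms and the sum of the absolute values of the coefficients are always at most $B$. Its \emph{weight} is the expected sum of the absolute values of the coefficients \emph{of degree one}.

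\begin{lemma}[Expansion Lemma]\label{l:exp}
Fix rationals $0<\theta<1$ and $B\ge1$, and put $\zeta=\theta/(4B^2)$ and $\zeta_0=\theta\zeta/(16B)$. Let $\I_0,\dots,\I_\ell$ be index sets on which $|y_i|\le\zeta_0$. Suppose that
\begin{itemize}
\item[(i)] for $j<\ell$ and $i\in\I_j$, $y_i$ has an expansion in variables from $\I_{j+1}$, of size at most $B$ and weight at most $1-\theta$, which runs in expected time $O(j+1)$;
\item[(ii)] for $i\in\I_\ell$, a sign with mean $y_i/\zeta$ can be produced in expected time at most $T$.
\end{itemize}
Then for $i\in\I_0$, a sign with mean $y_i/\zeta$ can be produced in expected time $O(1+(1-\theta/2)^\ell T)$.
\end{lemma}

\begin{proof}
For $j=\ell$ let $\Sign(i,j)$ be the procedure in (ii). For $j<\ell$, let $\Phi$ be the expansion of $y_i$, let $\lambda$ be its weight, and let $\Phi_0$ be its constant term. Then $|\E\Phi_0|\le\zeta_0+B\zeta_0\le\theta\zeta/8$. Procedure $\Sign(i,j)$ takes one of three branches.
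\begin{itemize}
\item With probability $\theta/4$, return a sign with mean $4\E\Phi_0/(\theta\zeta)$, using Corollary~\ref{c:amp}.
\item With probability $1-\theta/2$, flip a $\lambda/(1-\theta/2)$-coin. This is possible by Lemma~\ref{l:huber}, since one sample of $\Phi$ gives a $\lambda/B$-coin. On tails return $0$. On heads, repeatedly draw $\Phi$, selecting each linear term $gy_{i'}$ with probability $|g|/B$, until a term is selected. Return $\operatorname{sgn}(g)\,\Sign(i',j+1)$.
\item With probability $\theta/4$, draw $\Phi$ once, and select each term $gy_{i_1}\cdots y_{i_k}$ with $k\ge2$ with probability $4|g|\zeta^{k-1}/\theta$. These probabilities sum to at most $1$. Return $0$ if no term is selected. Otherwise return $\operatorname{sgn}(g)\prod_s\Sign(i_s,j+1)$, using independent calls.
\end{itemize}
By downward induction on $j$, the branches contribute $1/\zeta$ times the expectations of the constant, linear and higher parts of $\Phi$. So the output has mean $y_i/\zeta$.

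The loop in the second branch is entered with probability $\lambda$ and lasts $B/\lambda$ rounds in expectation. Thus a call costs $O(j+1)$ in expectation, apart from its recursive calls. The expected number of these is at most $\lambda+\zeta B^2\le1-\theta/2$. Hence the expected number of calls at depth $j$ is at most $(1-\theta/2)^j$, and summing over $j$ completes the proof.
\end{proof}

\section{Algorithm \Gen}\label{s:alg}

The algorithm exposes the neighbourhoods of the vertices in a random order, one edge at a time. We first describe the conditional problems that arise.

An \emph{instance} $I$ consists of a vertex set $V$, degrees $d_u\ge0$ and a set of forbidden pairs, such that the set $\G(I)$ of simple graphs with these degrees and no forbidden edge is non-empty. Write $\pr_I$ for the uniform measure on $\G(I)$. A pair $uw$ is \emph{live} if $u\ne w$, it is not forbidden, and $d_u,d_w\ge1$. For a live pair $e$, the instance $I|\bar e$ is obtained by forbidding $e$. The instance $I|e$ is obtained by forbidding $e$ and lowering the degrees of its ends by one. We call these operations \emph{conditionings}: they describe the rest of the graph given that $e$ is absent or present. Conditioning on the absence of a pair that is not live does nothing.

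An instance also carries rational \emph{vertex weights} $h_u$, a \emph{scale} $S$, a degree bound $D$ and a distinguished vertex $z$. These are unchanged by conditioning. Write $d(A)=\sum_{u\in A}d_u$, and call $d(A)/S$ the \emph{mass} of $A$. Put
\[
r_{uw}=\frac{h_uh_wd_ud_w}{S},\qquad
p_{uw}=\begin{cases}r_{uw}/(1+r_{uw})&\text{if $uw$ is live,}\\0&\text{otherwise,}\end{cases}
\qquad k_u(w)=\frac{p_{uw}(1-p_{uw})}{d_u},
\]
the last for $d_u\ge 1$. Define the \emph{error} $y_I(e)$ by
\[
\pr_I(e)=p_e+p_e(1-p_e)\,y_I(e),
\]
with $y_I(e)=0$ if $e$ is not live. We call $I$ \emph{$(C,\delta)$-balanced} if
\begin{itemize}
\item[(B1)] $1/C\le h_u\le C$ and $d_u\le D\le\delta S$ for all $u$, and $|d(V)/S-1|\le\delta$;
\item[(B2)] the vertices with $d_u>CS/D$ have total mass at most $\delta$;
\item[(B3)] for each $u\ne z$, the vertices $w$ with $uw$ forbidden have total mass at most $\delta$;
\item[(B4)] $|\sum_wp_{uw}-d_u|\le\delta d_u$ for all $u$.
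\end{itemize}

When discussing balanced instances we fix $C$ and take $\delta$ sufficiently small. The letter $c$ denotes positive constants depending only on $C$, and $o(1)$ denotes a quantity that tends to zero with $\delta$, uniformly over instances. Let $L=\{w\ne z:1\le d_w\le CS/D\}$. The mass of $V\setminus L$ is at most $2\delta$. Since $r_{uw}\le C^3$ for $w\in L$, we have
\begin{equation}\label{e:p}
p_{uw}\le C^2\frac{d_ud_w}S\ \text{ always};\qquad
p_{uw}\ge c\,\frac{d_ud_w}S\ \text{ and }\ 1-p_{uw}\ge c\ \text{ if $w\in L$ and $uw$ is live}.
\end{equation}
A conditioning changes each $r_{uw}$ by $O(D/S)$. For live $uw$ we have $p_{uw}/d_u=h_uh_w(d_w/S)/(1+r_{uw})$. So, as long as $d_u$ stays positive,
\begin{equation}\label{e:stable}
\text{a conditioning changes the vectors $(p_{uw}/d_u)_w$ and $(k_u(w))_w$ by $O(D/S)$ in $\ell^1$.}
\end{equation}
In particular, it preserves (B1)--(B4) with $\delta+O(D/S)$ in place of $\delta$.

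A \emph{query} reads $d_u$, $h_u$ or $d(V)$, tests whether a pair is forbidden, or draws a vertex with probability proportional to its degree. The next three lemmas are proved in Section~\ref{s:proofs}. In each of them $I$ is $(C,\delta)$-balanced.

\begin{lemma}\label{l:approx}
If $e$ is live, then $0<\pr_I(e)<1$ and $y_I(e)=o(1)$.
\end{lemma}

\begin{lemma}\label{l:slow}
An exactly uniform member of $\G(I)$ can be generated in expected time $S^{O(1)}$.
\end{lemma}

\begin{lemma}\label{l:contract}
There are $\theta>0$ and $B$, depending only on $C$, such that each $y_I(e)$ has an expansion of size at most $B$ and weight at most $1-\theta$. Its variables are errors of instances obtained from $I$ by at most $B$ conditionings, and it uses $O(1)$ queries and other steps in expectation.
\end{lemma}

\subsection{\Nb}

Call $I$ \emph{$(C,\delta)$-robust} if every instance obtained from it by at most $\log^2S$ conditionings is $(C,\delta)$-balanced. Let $\zeta$ be given by Lemmas~\ref{l:exp} and~\ref{l:contract}, and suppose that $d_z\ge1$.

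\begin{quote}
\textbf{procedure} $\Nb(I)$:\\
\textbf{repeat}\\
\hspace*{1.5em}draw $w$ with probability proportional to $d_w$;\\
\hspace*{1.5em}\textbf{if} $zw$ is live, produce a sign $Z$ with mean $y_I(zw)/\zeta$, and\\
\hspace*{3em}\textbf{return} $w$ with probability $p_{zw}\big(1+(1-p_{zw})\zeta Z\big)S/(2C^2d_zd_w)$.
\end{quote}

\begin{lemma}\label{l:nb}
For every $C$ there is $\delta_0>0$ with the following property. If $I$ is $(C,\delta_0)$-robust and queries to $I$ take constant time, then $\Nb(I)$ returns $w$ with probability $\pr_I(zw)/d_z$, in expected time $O(1)$.
\end{lemma}

\begin{proof}
The return probability lies in $[0,1]$ by~\eqref{e:p}. One round returns $w$ with probability $\pr_I(zw)S/(2C^2d_zd(V))$. These numbers sum to at least $1/(4C^2)$, because $\sum_w\pr_I(zw)=d_z$. So it remains to produce $Z$ in expected time $O(1)$.

Apply Lemma~\ref{l:exp} with $\ell=\lfloor B^{-1}\log^2S\rfloor$, where $\I_j$ indexes the errors of instances at most $Bj$ conditionings from $I$. Lemma~\ref{l:approx} bounds these errors by $\zeta_0$ if $\delta_0$ is small. We store such an instance as a list of conditionings, and draw its vertices by rejection from those of $I$. A query then costs $O(j+1)$ in expectation, and Lemma~\ref{l:contract} gives (i).

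For (ii), generate a graph by Lemma~\ref{l:slow}, and let $X_e$ indicate whether it contains $e$. The variable $(X_e-p_e)/(p_e(1-p_e))$ is $O(S)$, and its mean is the required error. So Corollary~\ref{c:amp} gives (ii) with $T=S^{O(1)}$, and $(1-\theta/2)^\ell T=O(1)$.
\end{proof}

\subsection{\Run}

From here to the end of Section~\ref{s:time}, $\bfd$ is the $\eps$-tame input, and $d'$ denotes the residual degrees of the current instance. We take $\eps$ rational, and a small rational $\gamma=\gamma(\eps)>0$. We assume that $M$ is large in terms of $\eps$, since otherwise exhaustive search suffices. Constants in $O(\gamma)$ depend on $\eps$ but not on $\gamma$. Put $x_u=d_u/\sqrt M\le\eps^{-1/2}$, and divide the vertices into boundedly many \emph{classes} $V_i=\{u:(i-1)\gamma<x_u\le i\gamma\}$.

Let $U_0=V$, and form $U_{j+1}$ by keeping each vertex of $U_j$ independently with probability $1-\eps\gamma/3$. Put $t_j=(1-\eps\gamma/3)^j$ and $S_j=t_j^2M$. Let $j^*=O(\log M)$ be the first $j$ with $S_j\le M^\lambda$. Here $\lambda=\lambda(\eps)>0$ is small enough that Lemma~\ref{l:slow} takes time $O(M)$ at this scale. In stage $j$, each vertex of $U_j\setminus U_{j+1}$ has a turn, during which it is the distinguished vertex $z$. \emph{Test $j$} consists of the conditions
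\begin{itemize}
\item[(a)] $|d'_u-t_jd_u|\le\gamma\sqrt{S_j}$ for each $u\in U_j$ whose turn has not begun;
\item[(b)] $\sum_i|d'(V_i)-t_j^2d(V_i)|\le\gamma S_j$.
\end{itemize}

\begin{quote}
\textbf{procedure} \Run:\\
let $I$ have degrees $\bfd$ and no forbidden pairs, and draw $U_0,\dots,U_{j^*}$;\\
\textbf{for} $j=0,\dots,j^*-1$:\\
\hspace*{1.5em}\textbf{abort} if test $j$ fails;\\
\hspace*{1.5em}\textbf{for} each $z\in U_j\setminus U_{j+1}$, in increasing order:\\
\hspace*{3em}\textbf{while} $d'_z>0$:\\
\hspace*{4.5em}set the parameters of $I$ by Lemma~\ref{l:bal}, and let $w\gets\Nb(I)$;\\
\hspace*{4.5em}record the edge $zw$, set $I\gets I|zw$, and \textbf{abort} if test $j$ fails;\\
\hspace*{3em}delete $z$;\\
\textbf{abort} if test $j^*$ fails, and otherwise complete the graph by Lemma~\ref{l:slow}.
\end{quote}

\subsubsection{Parameters in \Run}

\begin{lemma}\label{l:weights}
There is $C_0=C_0(\eps)$ such that, in time $O(M)$, we can find rational weights $h_u\in[1/C_0,C_0]$, constant on each class, with
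\begin{equation}\label{e:h}
\sum_w\frac{d_w}{M}\cdot\frac{h_uh_w}{1+h_uh_wx_ux_w}=1+O(\gamma)\qquad\text{for all }u.
\end{equation}
\end{lemma}

\begin{proof}
Maximise the sum of the binary entropies of the entries, over symmetric matrices with entries in $[0,1]$ and row sums $d_u$. Since $q$ is an interior point, so is the maximiser. By Lagrange multipliers, its odds have the form $e^{\beta_u+\beta_w}$. Hence $h_u=e^{\beta_u}/x_u$ solves~\eqref{e:h} with no error term. We now bound this solution.

Put $\mu_u=d_u/M$, $Z_{uw}=h_uh_w$, $W_{uw}=Z_{uw}/(1+x_ux_wZ_{uw})$ and $W^0_{uw}=q_{uw}/(x_ux_w)$. Then
\begin{equation}\label{e:rows}
\sum_w\mu_w(W_{uw}-W^0_{uw})=0\qquad\text{for all }u.
\end{equation}
Put $Z^0_{uw}=W^0_{uw}/(1-q_{uw})$, which lies in $[\eps,\eps^{-2}]$. Then
\[
W_{uw}-W^0_{uw}=\frac{Z_{uw}-Z^0_{uw}}{(1+x_ux_wZ_{uw})(1+x_ux_wZ^0_{uw})}.
\]
This has the sign of $\log(Z_{uw}/Z^0_{uw})$, and has absolute value at least some $c_1(\eps)>0$ whenever that logarithm has absolute value at least $1$. By~\eqref{e:rows} and symmetry, $\sum\mu_u\mu_w(W_{uw}-W^0_{uw})\log Z_{uw}=0$. Therefore
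\[
\sum\mu_u\mu_w(W_{uw}-W^0_{uw})\log(Z_{uw}/Z^0_{uw})\le2\max|\log Z^0_{uw}|=O(1),
\]
and so $\sum\mu_u\mu_w|\log Z_{uw}|=O(1)$. As $h_u^2=Z_{uv}Z_{uw}/Z_{vw}$, we get $\sum\mu_u|\log h_u|=O(1)$.

Suppose some $h_u$ is very large. By Markov's inequality, $W_{uw}-W^0_{uw}\ge c_1$ outside a set of $w$ of very small $\mu$-measure. On that set the difference is at least $-1/\eps$. This contradicts~\eqref{e:rows}, so $\max h_u=O(1)$. Also $1=\sum_w\mu_wW_{uw}\le h_u\max_wh_w$, which bounds $h_u$ from below.

In this bounded range, the function $\sum_w\mu_whh_w/(1+hh_wxx_w)$ has derivative in $h$ bounded below, and bounded derivative in $x$. So weights in the same class differ by $O(\gamma)$. Rounding gives a solution of~\eqref{e:h} in which each class has one weight, a multiple of $\gamma$. There are boundedly many candidates. Each can be checked, up to $O(\gamma)$, in constant time from the numbers $d(V_i)$.
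\end{proof}

\begin{lemma}\label{l:bal}
Suppose that \Run\ is in stage $j$ and has not aborted. Take $S=S_j$ and $D=\lfloor2\sqrt{S/\eps}\rfloor$, and give the vertices other than $z$ the weights of Lemma~\ref{l:weights}. In constant time we can find a weight for $z$ that makes $I$ $(C,O(\gamma))$-robust, where $C$ depends only on $\eps$. The same conclusion holds after test $j^*$ is passed, with $S=S_{j^*}$ and all weights as in Lemma~\ref{l:weights}.
\end{lemma}

\begin{proof}
Since $S\ge M^\lambda/2$, we have $(D/S)\log^2S\le\gamma$. So it suffices to prove that $I$ is balanced. Conditions (a) and (b) give (B1), apart from the weight of $z$. They also give (B2) if $C\ge4/\eps$. All forbidden pairs contain $z$, which gives (B3). For remaining vertices $u\ne z$ we have $d'_u/\sqrt S=x_u+O(\gamma)$. By (b), the class masses differ from their original values by at most $\gamma$ in total. So~\eqref{e:h} gives (B4) at $u$. This also proves the last assertion.

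Let $d^*$ be the residual degree of $z$ at the start of its turn, and let $R$ be the set of its neighbours found since then. At the start of the turn, the argument above gave $\sum_wp_{zw}=(1+O(\gamma))d^*$ with the original weight $h_z$. Let $p^*_w$ be the value that $p_{zw}$ had then, but computed with weight $2h_z$. All odds are bounded, so doubling multiplies each term by at least $1+c_2$, and $p^*_w\le1-c_2$, for some $c_2(\eps)>0$. Thus $\sum_wp_w^*\ge d^*$ for small $\gamma$, and
\[
T:=\sum_{w\notin R}p^*_w\ge d^*-(1-c_2)|R|\ge\max\{d'_z,\ c_2d^*\}.
\]
If $z$ now has weight $2h_zd^*/T\le2C_0/c_2$, then for $w\notin R$ the odds of $p_{zw}$ are $d'_z/T\le1$ times the odds of $p^*_w$. By concavity of $r/(1+r)$, we get $\sum_wp_{zw}\ge d'_z$. If instead $z$ has weight $1/(4C_0)$, this sum is at most $d'_z/2$.

So $\sum_wp_{zw}/d'_z$, which is a Lipschitz function of the weight of $z$, takes the value $1$ in $[1/(4C_0),2C_0/c_2]$. It can be evaluated up to $O(\gamma)$ from the numbers $d'(V_i\setminus(R\cup\{z\}))$. A search over multiples of $\gamma$ now gives (B4) at $z$.
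\end{proof}

We fix $\gamma$ so small that the $O(\gamma)$ in Lemma~\ref{l:bal} is at most the $\delta_0$ of Lemma~\ref{l:nb}.

\subsection{Uniformity}

For a graph $G$ with degree sequence $\bfd$, a \emph{replay} of \Run\ on $G$ draws fresh sets $U_j$, answers each call of \Nb\ with a uniformly random unexposed neighbour of $z$ in $G$, and performs the same tests. Let $g(G)$ be the probability that the replay does not abort.

\begin{lemma}\label{l:good}
For every $G$ with degree sequence $\bfd$, we have $g(G)\ge3/4$.
\end{lemma}

\begin{proof}
The number $|N_G(u)\cap U_j|$ is binomial with mean $t_jd_u\le\sqrt{S_j/\eps}$. By Chernoff's bound, it is within $\gamma\sqrt{S_j}/10$ of its mean except with probability $\exp(-\Omega(\sqrt{S_j}))$. The degree sum of $V_i\cap U_j$ in $G[U_j]$ has mean $t_j^2d(V_i)$ and variance $O(t_j^2M+t_j^3M\Delta)=O(S_j^{3/2})$. By Chebyshev's inequality, these sums deviate by at most $\gamma S_j/10$ in total, except with probability $O(S_j^{-1/2})$. As $S_j\ge M^\lambda/2$, all these bounds hold for all $u$ and $j\le j^*$ with probability at least $3/4$.

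During stage $j$, each quantity in (a) or (b) lies between the corresponding quantities for $U_{j+1}$ and $U_j$. The two means differ by at most $\gamma\sqrt{S_j}/3$ in (a), and by at most $2\gamma S_j/3$ in total in (b). So every test is passed.
\end{proof}

\begin{quote}
\textbf{Algorithm} $\Gen(\bfd)$:\\
compute the weights of Lemma~\ref{l:weights};\\
\textbf{repeat}: call \Run, and if it produces a graph $G$, \textbf{output} $G$ with probability $1/(2g(G))$.
\end{quote}

The last step is implemented using
\[
\frac1{2g}=\sum_{k\ge0}2^{-k-1}\big(2(1-g)\big)^k .
\]
Choose $k$ with probability $2^{-k-1}$, and accept if $k$ independent $2(1-g)$-coins all show heads. A replay is a $(1-g)$-coin, so Lemmas~\ref{l:huber} and~\ref{l:good} provide these coins.

Let $N$ be the number of graphs with degree sequence $\bfd$. In a replay on a uniformly random graph, the unexposed part is always uniform in $\G(I)$, given the history. So the next neighbour is $w$ with probability $\pr_I(zw)/d'_z$. By Lemmas~\ref{l:slow}, \ref{l:nb} and~\ref{l:bal}, \Run\ has the same law as this replay. It therefore produces each $G$ with probability $g(G)/N$. Hence each round of \Gen\ outputs each $G$ with probability exactly $1/(2N)$. The output is uniform, and the expected number of rounds is $2$.

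\subsection{Time complexity}\label{s:time}

Keep an array containing $d'_u$ copies of each vertex $u$, with a list of the positions of the copies. A copy is deleted by exchanging it with the last entry. Mark the exposed neighbours of $z$, and maintain the class totals. Every query then takes constant time, and each edge costs $O(1)$ in expectation by Lemmas~\ref{l:nb} and~\ref{l:bal}.

After a new edge, the test needs to examine only the new neighbour and the class totals. Drawing the sets $U_j$ and testing at the start of each stage costs $O(\sum_j\E|U_j|)=O(n)$. The final use of Lemma~\ref{l:slow} costs $O(M)$. A replay also costs $O(M)$ in expectation, and the acceptance step uses $O(1)$ replays in expectation. This proves Theorems~\ref{t:main} and~\ref{t:tame}, given Lemmas~\ref{l:approx}--\ref{l:contract}.

\subsection{Proofs of Lemmas~\ref{l:approx}, \ref{l:slow} and~\ref{l:contract}}\label{s:proofs}

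We return to a general instance, with degree sequence $d$, that satisfies (B1)--(B4). Vertices of degree zero are ignored.

\subsubsection{Alternating trails}

Let $a$ and $v$ be vertices, possibly equal. Let $G$ avoid the forbidden pairs and have degree sequence $d$ or $d-\one_a-\one_v$. With $X$ its adjacency matrix, put
\[
A^0_{uw}=p_{uw}(1-X_{uw}),\qquad A^1_{uw}=(1-p_{uw})X_{uw},\qquad\alpha_u=\sum_wA^0_{uw}.
\]
By~\eqref{e:p}, the vertices outside $L$ contribute $o(d_u)$ to $\sum_wp_{uw}$, and the neighbours of $u$ in $L$ contribute at most $(1-c)d_u$. So (B4) gives $cd_u\le\alpha_u\le2d_u$. For a walk $W=(u_0,\dots,u_{2k+1})$ from $a$ to $v$, define
\[
\phi^0_G(W)=\Big(\sum_u\alpha_u\Big)\,\frac{A^0_{u_0u_1}A^1_{u_1u_2}A^0_{u_2u_3}\cdots A^0_{u_{2k}u_{2k+1}}}{\alpha_{u_0}\alpha_{u_1}\cdots\alpha_{u_{2k+1}}},
\]
and define $\phi^1_G(W)$ by interchanging $A^0$ and $A^1$ in the product. A \emph{trail} is a walk that repeats no pair. Fix an integer $T$, and let $k=2+\mathrm{Bin}(T,1/2)$. Let $\Sigma^s(G)$ be the expectation, over $k$, of the sum of $\phi^s_G$ over trails of length $2k+1$ from $a$ to $v$.

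\begin{lemma}\label{l:trail}
There is $\rho=\rho(C)<1$ such that $\Sigma^0(G)=1+O(\rho^T)+o(1)$, where only the $o(1)$ depends on $T$. The same holds for $\Sigma^1(G)$ if $a\ne v$, the pair $av$ is forbidden and $G$ has degree sequence $d$.
\end{lemma}

\begin{proof}
We first sum over all walks. Let $\pi$ be the probability measure proportional to $\alpha$, and put $Q_s(u,w)=A^s_{uw}/\alpha_u$. Both matrices are self-adjoint on $L^2(\pi)$, and $Q_0$ is stochastic. We have
\[
\sum_wA^1_{uw}-\alpha_u=\deg_G(u)-\sum_wp_{uw}.
\]
So the row sums of $Q_1$ are at most $1+o(1)$, and they equal $1+o(1)$ wherever $\deg_G(u)=d_u$. Multiply $Q_1$ by a suitable $1-o(1)$ and add a non-negative diagonal, to obtain a self-adjoint stochastic matrix $\tilde Q_1$. As $\pi(a),\pi(v)=o(1)$,
\begin{equation}\label{e:tilde}
\|(Q_1-\tilde Q_1)f\|_{L^2(\pi)}=o(1)\|f\|_\infty .
\end{equation}

If $w\in L$ and $uw$ is live, then $A^0_{uw}+A^1_{uw}\ge\min\{p_{uw},1-p_{uw}\}\ge cd_ud_w/S$. By (B4) and~\eqref{e:p}, the live partners of any vertex have mass at least $c$. By (B3), those of a vertex other than $z$ have all but $o(1)$ of the mass. Hence any two rows of $(Q_0+\tilde Q_1)/2$ have overlap at least $c$. By Dobrushin's bound on the eigenvalues, this self-adjoint matrix has norm at most $1-c$ on functions of mean zero. For such a function $f$,
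\[
\|f+Q_0\tilde Q_1f\|^2\le2\|f\|^2+2\langle Q_0f,\tilde Q_1f\rangle\le2\|f\|^2+\tfrac12\|(Q_0+\tilde Q_1)f\|^2\le4\rho^2\|f\|^2
\]
for some $\rho=\rho(C)<1$.

For $i\in\{0,1\}$ let $R_i=Q_1(Q_0Q_1)^i\big((\mathrm{Id}+Q_0Q_1)/2\big)^T$. The functions $f_u(w)=Q_0(u,w)/\pi(w)$ have mean $1$, and are $O(1)$ by~\eqref{e:p}. Replacing $Q_1$ by $\tilde Q_1$ one factor at a time, using~\eqref{e:tilde}, we obtain
\[
\frac{(Q_0R_iQ_0)(u,u')}{\pi(u')}=\langle f_u,R_if_{u'}\rangle=1+O(\rho^T)+o(1)
\]
uniformly in $u$ and $u'$. The expected sum of $\phi^0_G$ over all walks is this quantity with $i=1$ and $(u,u')=(a,v)$. The expected sum of $\phi^1_G$ is $\sum_{u,u'}Q_1(a,u)Q_1(v,u')\langle f_u,R_0f_{u'}\rangle$. Both have the required value.

It remains to discard the walks that are not trails. A contributing walk is determined by its oriented edges of $G$. Call such an edge \emph{inner} unless it is the first or last step. Each factor $A^0_{uw}/(\alpha_u\alpha_w)$ is $O(1/S)$, and $A^1_{uw}\le1$. So $\phi^0_G=O(S^{-k})$, and there are $k$ inner edges. Likewise $\phi^1_G=O(S^{1-k}/(d_ad_v))$, there are $k-1$ inner edges, and the other two edges can be chosen in $d_ad_v$ ways.

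There are at most $2S$ oriented edges, of which at most $2D$ meet any given vertex. Hence the walks in which a vertex of an inner edge occurs twice contribute $O(D/S)=o(1)$. All other contributing walks are trails. Indeed, every step except possibly the first and last of $\phi^1_G$ contains a vertex of an inner edge, and those two steps are different pairs because $av$ is forbidden.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:approx}]
Write $e=av$. Let $\G^0$ consist of the graphs in $\G(I)$ without $e$, and $\G^1$ of those with $e$, with that edge deleted. Define $\phi^s$ using the degrees of $I$, with $e$ also forbidden.

Exchanging edges and non-edges along a trail $W$ is a bijection between the pairs $(G,W)$ with $G\in\G^0$ and $\phi^1_G(W)>0$, and the pairs $(G',W)$ with $G'\in\G^1$ and $\phi^0_{G'}(W)>0$. It changes each $\alpha_u$ by $O(Td_uD/S)=o(\alpha_u)$. So
\[
\frac{\phi^0_{G'}(W)}{\phi^1_G(W)}=(1+o(1))\frac{r_{u_0u_1}r_{u_2u_3}\cdots r_{u_{2k}u_{2k+1}}}{r_{u_1u_2}\cdots r_{u_{2k-1}u_{2k}}}=(1+o(1))\,r_{av}.
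\]
Sum over all pairs and apply Lemma~\ref{l:trail}, taking $T$ large and then $\delta$ small. This gives $|\G^1|=(1+o(1))r_{av}|\G^0|$, so both sets are non-empty. With $O_e=|\G^1|/|\G^0|$, we have
\[
y_I(e)=\Big(\frac{O_e}{r_{av}}-1\Big)\frac{1+r_{av}}{1+O_e}=o(1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:slow}]
We use Tutte's reduction to matchings, as in~\cite{JS90}. Form a graph $\Gamma$ with $d_u$ \emph{points} for each vertex $u$. For each live pair $uw$ add two adjacent nodes, one joined to all points of $u$ and the other to all points of $w$. A matching of $\Gamma$ represents the graph formed by the pairs whose two nodes are both matched to points. The perfect matchings represent the members of $\G(I)$, each exactly $\prod d_u!$ times.

A matching that misses exactly two given nodes represents a graph with degree sequence $d$ or $d-\one_a-\one_v$, where $a$ and $v$ are determined by those nodes. Each graph arises from at most $\prod d_u!$ such matchings. By Lemma~\ref{l:trail} with $T$ a large constant, a graph of the second kind is turned into a member of $\G(I)$ by an exchange along a trail of bounded length. So there are at most $S^{O(1)}|\G(I)|$ of them.

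Let $\mathcal M$ be the set of matchings that miss at most two nodes. We have shown that a fraction $S^{-O(1)}$ of them are perfect. Jerrum and Sinclair~\cite{JS89} give an explicit Markov chain on $\mathcal M$ with the following property, for any graph $\Gamma$ with a perfect matching. After a number of steps polynomial in $|\Gamma|$, in the reciprocal of this fraction and in $\log(1/\eta)$, its law $\nu$ is within a factor $1\pm\eta$ of the uniform law $\upsilon$ at every state. We start the chain at a perfect matching found by Edmonds' algorithm.

With probability $1-\eta$, output the final state of the chain. Otherwise compute the probability measure $(\upsilon-(1-\eta)\nu)/\eta$ by exhaustive calculation, and sample from it. The result has law exactly $\upsilon$. The calculation takes a number of bit operations polynomial in $2^{|\Gamma|^2}$ and $\log(1/\eta)$. So $\eta=2^{-\lceil S^b\rceil}$, for a large constant $b$, gives expected time $S^{O(1)}$. Repeat until the matching is perfect.
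\end{proof}

\subsubsection{The expansion of an error}

Write $y(f\mid\omega)$ for the error of the pair $f$ after the conditionings $\omega$. The symbols $p$ and $k$ refer to $I$ unless stated otherwise.

We write $Y\approx Y'$ if, for every $\eta>0$, there is $B=B(C,\eta)$ such that, for all sufficiently small $\delta$, the difference $Y-Y'$ has an expansion of weight at most $\eta$ and size at most $B$, with the other properties in Lemma~\ref{l:contract}. All such statements are uniform in the vertices involved. Note that $\approx$ asserts an \emph{exact} expansion of the difference. A function is \emph{computable} if it can be evaluated with $O(1)$ queries and other steps. We use three rules.

\smallskip\noindent\emph{Sums.} Expansions can be added, and independent expansions can be multiplied. Suppose that $g(w)=O(d_w/S)$ is computable. To expand $\sum_wg(w)Y(w)$, draw $w$ with probability $d_w/d(V)$, and multiply an expansion of $Y(w)$ by $g(w)d(V)/d_w$. The weight is the sum over $w$ of $|g(w)|$ times the weight for $Y(w)$. Thus, up to $\approx$, we may drop bounded terms of degree other than one, change bounded coefficients by $o(1)$, and ignore a set of $w$ of mass $o(1)$.

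\smallskip\noindent\emph{Chain rule.} Let $\omega$ prescribe values $\xi_1,\dots,\xi_t\in\{0,1\}$ for the indicators of distinct pairs $e_1,\dots,e_t$. Let $p_i$ and $y_i$ be the values of $p$ and $y$ for $e_i$ after the first $i-1$ conditionings. Then
\begin{equation}\label{e:chain}
\pr_I(\omega)=m(\omega)\prod_i\big(1+(\xi_i-p_i)y_i\big),\qquad m(\omega)=\prod_ip_i^{\xi_i}(1-p_i)^{1-\xi_i}.
\end{equation}

\noindent\emph{Degrees.} If $d_u\ge1$, then $\sum_w\pr_I(uw)=d_u$. Hence
\begin{equation}\label{e:deg}
\sum_wk_u(w)\,y(uw)=1-\sum_wp_{uw}/d_u\approx0.
\end{equation}
By~\eqref{e:stable}, the same coefficients $k_u(w)$ may be used after boundedly many conditionings that leave $d_u$ positive.

\smallskip
The next lemma lets us change a conditioning inside an average.

\begin{lemma}\label{l:dec}
Let $e$ be live, and let $u\ne u'$. Let $g$ be computable, with $g(w)=O\big((d_w/S)\min\{1,d_uD/S\}\big)$. Then
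\begin{align}
\sum_{w\in L}g(w)\big[y(uw\mid e)-y(uw\mid\bar e)\big]&\approx0,\label{e:d1}\\
\sum_{w\in L}g(w)\big[y(uw\mid e,\ov{u'w})-y(uw\mid\bar e,\ov{u'w})\big]&\approx0.\label{e:d2}
\end{align}
\end{lemma}

\begin{proof}
If $d_u<\delta^{-1/2}$, then $d_uD/S\le\delta^{1/2}$ and both sums have weight $o(1)$. So assume $d_u\ge\delta^{-1/2}$. Put $I_1=I|e$ and $I_0=I|\bar e$, and let $F(w,\xi)$ be bounded and computable. Take a uniform graph in $\G(I_s)$, with adjacency matrix $X$, and a uniformly random neighbour $w$ of $u$ in it. Let $H_s=\E F(w,X_{u'w})$. We first show that $H_1\approx H_0$.

Fix a large integer $K$. Below, constants in $O(K^{-1/2})$ do not depend on $K$. Let $\nu$ be the law of $(w,\xi)$, where $w$ has probability proportional to $p_{uw}$ and $\xi$ is a $p_{u'w}$-coin. It can be sampled by rejection. Let $\bar F$ be the average of $F$ over $K$ independent samples from $\nu$. The expansion draws $\bar F$ first, and the identities below hold for each of its values.

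Consider sequences $\omega=(w_i,\xi_i)_{i\le K}$ with the $w_i$ distinct and $uw_i\ne e$. Identify $\omega$ with the event that $uw_i$ is an edge and $X_{u'w_i}=\xi_i$ for all $i$. (If $u'w_i=e$, allow only $\xi_i=0$ and omit this condition from the event.) Put $f(\omega)=K^{-1}\sum_iF(w_i,\xi_i)-\bar F$. Let $N_s$ be the number of ordered $K$-tuples of distinct neighbours of $u$ in a member of $\G(I_s)$, so that $N_1/N_0=1+o(1)$. The entries of a random such tuple are exchangeable, and therefore
\begin{equation}\label{e:rep}
H_s-\bar F=\sum_\omega f(\omega)\,\pr_{I_s}(\omega)/N_s .
\end{equation}
In each of $I$, $I_0$ and $I_1$, the numbers $m(\omega)/N_0$ are $O(\prod_id_{w_i}/S)$. By (B4) and~\eqref{e:stable}, they are within $o(1)$ of $\nu^{\otimes K}$ in $\ell^1$. The mean of $|f|$ under $\nu^{\otimes K}$, averaged also over $\bar F$, is $O(K^{-1/2})$. So~\eqref{e:chain} turns~\eqref{e:rep} into an expansion whose constant term has mean absolute value $O(K^{-1/2})+o(1)$. Consequently $y(e)(H_s-\bar F)$ has an expansion of weight $O(K^{-1/2})+o(1)$.

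Let $p=p_e$, and let $p'$ be its value after conditioning on $\omega$. Computing $\pr_I(\omega,e)/p-\pr_I(\omega,\bar e)/(1-p)$ in two ways gives
\[
\big(1+(1-p)y(e)\big)\pr_{I_1}(\omega)-\big(1-py(e)\big)\pr_{I_0}(\omega)=\pr_I(\omega)\big(g_0+g_1\,y(e\mid\omega)\big),
\]
where
\[
g_0=\frac{p'}p-\frac{1-p'}{1-p},\qquad g_1=\frac{p'(1-p')}{p(1-p)}.
\]
Multiply by $f(\omega)/N_0$ and sum over $\omega$. By the preceding paragraph, the left side differs from $H_1-H_0$ by a quantity with an expansion of weight $O(K^{-1/2})+o(1)$.

On the right, $p'\le p$, and $(1-p')/(1-p)=1+o(1)$ because the odds change by $o(1)$. So $|g_0|,g_1\le2$. Moreover $g_0=o(1)$ unless $\omega$ contains an edge at an end of $e$ whose degree is less than $\delta^{-1/2}$. Such an end is either some $w_i$, or is $u'$ with some $\xi_i=1$. By~\eqref{e:p}, this has $\nu^{\otimes K}$-probability $O(K\delta^{1/2})=o(1)$. Now expand $\pr_I(\omega)$ by~\eqref{e:chain}. The linear terms with a factor $g_0$ have weight $o(1)$, and the remaining one has weight $O(K^{-1/2})+o(1)$. Since $K$ is arbitrary, $H_1\approx H_0$.

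If $F(w,\xi)=F(w)$, then $H_s\approx\sum_wF(w)k_u(w)y_{I_s}(uw)$. Take $F=g/k_u$ on those $w\in L$ for which $uw$ is live, and $F=0$ elsewhere. This is bounded by~\eqref{e:p}, and gives~\eqref{e:d1}. If $F(w,0)=F(w)$ and $F(w,1)=0$, then~\eqref{e:chain} gives
\[
H_s\approx\sum_wF(w)(1-p_{u'w})\Big[k_u(w)\,y_{I_s}(uw\mid\ov{u'w})-\frac{p_{uw}}{d_u}\,p_{u'w}\,y_{I_s}(u'w)\Big].
\]
The second terms for $s=0$ and $s=1$ agree up to $\approx$, by~\eqref{e:d1} applied at $u'$. Taking $F(w)=g(w)/(k_u(w)(1-p_{u'w}))$ on the same set gives~\eqref{e:d2}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:contract}]
Let $e=av$ be live, with $v\ne z$. Put $s_u=\sum_wk_u(w)$, so that $c\le s_u\le2$. Call $(w,b)$ \emph{admissible} if $w,b\in L\setminus\{a,v\}$ and $aw$, $vb$ and $wb$ are live. Write
\[
\langle Y\rangle=\sum_{(w,b)\text{ admissible}}k_a(w)k_v(b)\,Y(w,b).
\]
By (B3), the pairs that are not admissible have total coefficient $o(1)$.

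\smallskip\noindent\emph{Step 1: a switching.} For admissible $(w,b)$, replacing the edges $av,wb$ by $aw,vb$ shows that
\[
\pr_I(av,\ov{aw},\ov{vb},wb)=\pr_I(\ov{av},aw,vb,\ov{wb}).
\]
Apply~\eqref{e:chain} to each side, in the order written. Since $r_{av}r_{wb}=r_{aw}r_{vb}$, both prefactors are $(1+o(1))p_{av}(1-p_{aw})(1-p_{vb})p_{wb}$. Dividing by this product and comparing linear parts, we find $y(av)\approx Y_1+Y_2-Y_3$, where
\begin{align*}
Y_1&=p_{aw}\,y(aw\mid av)+(1-p_{aw})\,y(aw\mid\ov{av}),\\
Y_2&=p_{vb}\,y(vb\mid av,\ov{aw})+(1-p_{vb})\,y(vb\mid\ov{av},aw),\\
Y_3&=(1-p_{wb})\,y(wb\mid av,\ov{aw},\ov{vb})+p_{wb}\,y(wb\mid\ov{av},aw,vb).
\end{align*}
(If a pair stops being live because a degree reaches zero, then its coefficient here is $o(1)$, so the formulae remain valid.)

\smallskip\noindent\emph{Step 2: cancellation.} By~\eqref{e:p}, $p_{aw}=O(\min\{1,d_aD/S\})$. So~\eqref{e:d1} lets us replace $y(aw\mid av)$ by $y(aw\mid\ov{av})$ in $\langle Y_1\rangle$. Then~\eqref{e:deg} gives $\langle Y_1\rangle\approx0$.

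For $Y_2$, fix $w$ and sum over $b$. Apply~\eqref{e:d1} at $v$, first in $I|\ov{aw}$ with $e=av$, and then in $I|\ov{av}$ with $e=aw$. This replaces $y(vb\mid av,\ov{aw})$ by $y(vb\mid\ov{av},aw)$. Then~\eqref{e:deg} gives $\langle Y_2\rangle\approx0$. Hence
\begin{equation}\label{e:Y3}
s_as_v\,y(av)\approx-\langle Y_3\rangle .
\end{equation}
The coefficients on the right sum to $s_as_v-o(1)$, so we still need a saving.

\smallskip\noindent\emph{Step 3: removing a conditioning.} Let $I_w=I|av,\ov{aw}$. We claim that
\begin{equation}\label{e:remove}
\big\langle(1-p_{wb})\,y_{I_w}(wb\mid\ov{vb})\big\rangle\approx\big\langle(1-p_{wb})\,y_{I_w}(wb)\big\rangle .
\end{equation}
Only those $b$ for which $vb$ is live in $I|av$ need attention. Let $\sigma$ be the value of $p_{vb}$ in that instance, so that $\sigma=O(\min\{1,d_bD/S\})$. Split $\pr_{I_w}(wb)$ according to whether $vb$ is present, apply~\eqref{e:chain}, and divide by $p_{wb}(1-p_{wb})$. The presence of $vb$ changes $p_{wb}$ by a factor $1+O(1/d_b)$, and $\sigma/d_b=o(1)$. So the coefficient of $y_{I_w}(vb)$ is $o(1)$, and
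\[
y_{I_w}(wb)\approx\sigma\,y_{I_w}(wb\mid vb)+(1-\sigma)\,y_{I_w}(wb\mid\ov{vb}).
\]
Now fix $b$ and sum over $w$. Apply~\eqref{e:d2} in $I|av$, with $e=vb$, $u=b$, $u'=a$ and $g(w)=\sigma k_a(w)(1-p_{wb})$. This proves~\eqref{e:remove}.

\smallskip\noindent\emph{Step 4: the saving.} The instance $I_w$ does not depend on $b$, and~\eqref{e:deg} gives $\sum_bk_w(b)\,y_{I_w}(wb)\approx0$. Fix $w\in L\setminus\{a,v\}$ with $aw$ live. Since $v,w\ne z$, the $b$ for which $(w,b)$ is not admissible have mass $o(1)$. For the other $b$, \eqref{e:p} gives $k_v(b)(1-p_{wb})\ge c'k_w(b)$ for some $c'=c'(C)>0$. Therefore $\langle Y_3\rangle\approx Y$, where
\[
Y=\sum_{(w,b)\text{ admissible}}k_a(w)\Big\{\big[k_v(b)(1-p_{wb})-c'k_w(b)\big]y_{I_w}(wb)+k_v(b)p_{wb}\,y(wb\mid\ov{av},aw,vb)\Big\}.
\]
All coefficients are non-negative. Their sum is at most $s_as_v-c'\sum k_a(w)k_w(b)\le s_as_v-c''$, where $c''=c''(C)>0$.

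Put $\Lambda=4C^4$. By~\eqref{e:Y3},
\[
y(av)\approx(1-s_as_v/\Lambda)\,y(av)-Y/\Lambda .
\]
The rule for sums gives an unbiased estimator of $s_as_v$ with values in $[0,\Lambda]$. So the first term has an expansion of weight $1-s_as_v/\Lambda$, and the right side has one of weight at most $1-c''/\Lambda$. Taking $\eta=c''/(2\Lambda)$ in the definition of $\approx$ proves the lemma, for any rational $0<\theta\le c''/(2\Lambda)$.
\end{proof}

\section{Regular degree sequences}\label{s:reg}

If $d\le n/2$, then $\Delta^2=d^2\le nd/2=M/2$, and Theorem~\ref{t:main} applies with $\eps=1/2$. If $d>n/2$, generate an $(n-1-d)$-regular graph and take its complement. This takes expected time $O(n^2)=O(nd)$, and proves Theorem~\ref{t:reg}.

\section{Power-law degree sequences}\label{s:pl}

Suppose that $J\le c_0M$, with $c_0$ small and $M$ large. Note that $\Delta\le J\le\Delta^2$. We first expose the neighbourhoods of the $\lceil\sqrt J\,\rceil\le\Delta$ vertices of largest degree, one vertex at a time, by calls to \Nb. We use $S=M$, $D=\Delta$ and $h_u=1$ for all $u$.

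To check robustness, consider an instance at most $\log^2M$ conditionings from one that arises in this phase. Its degrees $d'$ are at most the original ones, and sum to at least $M-2J-2\log^2M$. This gives (B1). Fewer than $\Delta$ vertices have degree above $M/\Delta$, so these have mass at most $J/M$, which gives (B2). Every vertex, including $z$, has at most $\Delta+\log^2M$ forbidden partners. Any $\Delta$ vertices have degree sum at most $J$, and any $k$ vertices have degree sum at most $\max\{J,k^2\}$. So the forbidden partners have mass $O(c_0)$, which gives (B3). Finally, for $d'_u\ge1$,
\[
\sum_w\frac{p_{uw}}{d'_u}=\sum_{w:\ uw\text{ live}}\frac{d'_w}{M}(1-p_{uw})=1-O(c_0).
\]
Here we used that $p_{uw}\le1$ and $\sum_wp_{uw}\le d'_u\le\Delta$, whence $\sum_wd'_wp_{uw}\le J$. Thus every instance in this phase is $(1,O(c_0))$-robust. For small $c_0$, Lemma~\ref{l:nb} shows that each edge has the correct conditional distribution and costs $O(1)$ in expectation.

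The residual sequence has no forbidden pairs. Its maximum is at most $J/\lceil\sqrt J\,\rceil\le\sqrt J$, and its sum is at least $M-2J\ge2J$. Theorem~\ref{t:main} with $\eps=1/2$ completes the graph in expected time $O(M)$.

If $\bfd$ is power-law distribution-bounded with exponent $\tau>2$, put $\beta=1/(\tau-1)<1$. The $i$th largest degree is at most $(Kn/i)^\beta$. Hence $M=\Theta(n)$, $\Delta=O(n^\beta)$ and
\[
J=O(n^\beta\Delta^{1-\beta})=O\big(n^{1-(1-\beta)^2}\big).
\]
So $J\le c_0M$ for all large $n$, and Theorem~\ref{t:pl} follows.

\begin{thebibliography}{99}\small

\bibitem{Allendorf} D. Allendorf, U. Meyer, M. Penschuck, H. Tran and N. Wormald, Engineering uniform sampling of graphs with a prescribed power-law degree sequence, \emph{Proc. ALENEX} (2022).

\bibitem{AGPP} K. Anand, A. G\"obel, M. Pappik and W. Perkins, Perfect sampling for hard spheres from strong spatial mixing, arXiv:2305.02450.

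\bibitem{AJ} K. Anand and M. Jerrum, Perfect sampling in infinite spin systems via strong spatial mixing, \emph{SIAM J. Comput.} 51 (2022).

\bibitem{AGW} A. Arman, P. Gao and N. Wormald, Fast uniform generation of random graphs with given degree sequences, \emph{Random Structures Algorithms} 59 (2021); arXiv:1905.03446.

\bibitem{BH} A. Barvinok and J. A. Hartigan, The number of graphs and a random graph with a given degree sequence, \emph{Random Structures Algorithms} 42 (2013).

\bibitem{BKS} M. Bayati, J. H. Kim and A. Saberi, A sequential algorithm for generating random graphs, \emph{Algorithmica} 58 (2010).

\bibitem{CDS} S. Chatterjee, P. Diaconis and A. Sly, Random graphs with a given degree sequence, \emph{Ann. Appl. Probab.} 21 (2011).

\bibitem{FQW} W. Fu, Q. Qin and G. Wang, Spectral gap for the binary fixed-margin swap chain, arXiv:2606.22636.

\bibitem{GO} P. Gao and Y. Ohapkin, Subgraph probability of random graphs with specified degrees and applications to chromatic number and connectivity, \emph{Random Structures Algorithms} 62 (2023).

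\bibitem{GW17} P. Gao and N. Wormald, Uniform generation of random regular graphs, \emph{SIAM J. Comput.} 46 (2017).

\bibitem{GW18} P. Gao and N. Wormald, Uniform generation of random graphs with power-law degree sequences, \emph{Proc. SODA} (2018).

\bibitem{GLMP} A. G\"obel, J. Liu, P. Manurangsi and M. Pappik, Perfect sampling from rapidly mixing Markov chains, arXiv:2410.00882.

\bibitem{Huber} M. Huber, Nearly optimal Bernoulli factories for linear functions, \emph{Combin. Probab. Comput.} 25 (2016); arXiv:1308.1562.

\bibitem{IM} M. Isaev and B. D. McKay, Complex martingales and asymptotic enumeration, arXiv:1604.08305.

\bibitem{JS89} M. Jerrum and A. Sinclair, Approximating the permanent, \emph{SIAM J. Comput.} 18 (1989), 1149--1178.

\bibitem{JS90} M. Jerrum and A. Sinclair, Fast uniform generation of regular graphs, \emph{Theoret. Comput. Sci.} 73 (1990), 91--100.

\bibitem{KVV} I. Kryven, R. Versendaal and M. de Vries, Unified framework for asymptotically uniform iterative construction of generalised random graphs with local constraints, arXiv:2608.07239.

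\bibitem{LW} A. Liebenau and N. Wormald, Asymptotic enumeration of graphs by degree sequence, and the degree sequence of a random graph, arXiv:1702.08373.

\bibitem{MW} B. D. McKay and N. C. Wormald, Uniform generation of random regular graphs of moderate degree, \emph{J. Algorithms} 11 (1990).

\bibitem{OAI} OpenAI, Polynomial mixing of the switch chain for every graphical degree sequence, preprint (2026), github.com/openai/math.

\bibitem{Rob} S. J. Robertson, Mixing times of switch chains via high-dimensional expansion, arXiv:2610.09506.

\end{thebibliography}
\end{document}
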